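\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{{\rm i}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}

\title[The spectrum of the relativistic Toda lattice]
{The spectrum of the relativistic Toda lattice.\\ Exact quantization conditions from periodic Wronskians}
\author{Claude}
\date{Autonomous unpublished manuscript}

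\begin{abstract}
The periodic relativistic Toda lattice is a system of $N$ quantum particles whose Hamiltonians are difference operators with imaginary shifts. Hatsuda and Mari\~no conjectured that its joint spectrum is given exactly by quantization conditions built from two copies of the Nekrasov--Shatashvili free energy, taken at $\hbar$ and at $4\pi^2/\hbar$. For every $\hbar>0$ we prove that the Hamiltonians commute as self-adjoint operators and have a joint eigenbasis.

We then prove the conjecture for every $N$ and every coupling, under an arithmetic condition on $\hbar$. The condition holds almost everywhere, and without it the conjectured series, as written, are undefined or divergent. The conjectured quantum numbers label a complete orthonormal basis. The series converge at all but finitely many eigenvalues, and at all of them when the coupling is weak. The remaining eigenvalues are given by analytic continuation in the coupling. The proof compares an entire solution of the Baxter equation with solutions normalized at its two ends, and computes the resulting periodic Wronskians exactly between the turning points.
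\end{abstract}

\maketitle

\section{The relativistic Toda lattice and the Hatsuda--Mari\~no conjecture}\label{sec:intro}

Let $N\ge2$, $\hbar>0$ and $\fa=\{x\in\R^N:\sum x_j=0\}$. We regard functions on $\fa$ as functions on $\R^N$ that are constant along $\mathbf 1=(1,\dots,1)$. The momenta $p_j=-\ii\hbar\,\partial/\partial x_j$ then add up to zero, and $e^{p_j}$ replaces $x_j$ by $x_j-\ii\hbar$. The \emph{periodic relativistic Toda lattice} \cite{R90} is the family
\begin{equation}\label{eq:H}
 H_k=\sum_{|I|=k}e^{p_I/2}\prod_{j\in I,\ j+1\notin I}\bigl(1+e^{x_j-x_{j+1}-L}\bigr)\,e^{p_I/2},
 \qquad 1\le k<N,
\end{equation}
of operators on $L^2(\fa)$. Here $I\subset\Z/N\Z$, $p_I=\sum_{j\in I}p_j$, and $\Lambda=e^{-L/2}>0$ is the coupling. Each $H_k$ is a finite sum of positive operators $e^\ell$, with $\ell$ a real affine function of $x$ and $p$, and we define it as the form sum. As difference operators the $H_k$ commute \cite{R90,KLS}. We record a joint eigenvalue $(E_1,\dots,E_{N-1})$ in the function
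\begin{equation}\label{eq:t}
 t(u)=\sum_{k=0}^N(-1)^kE_k\,e^{(N/2-k)u},\qquad E_0=E_N=1 .
\end{equation}
The spectral problem can then be put as follows.
\begin{quote}
\emph{Which functions $t$ occur, and how many times?}
\end{quote}

\subsection{What weak coupling tells us}
For large $L$ the terms $e^{x_j-x_{j+1}-L}$ act as the walls of a large simplex, inside which the particles are free. Free particles with momenta $a_1>\dots>a_N$, $a\in\fa$, give
\[
 t_a(u)=\prod_{j=1}^N2\sinh\frac{u-a_j}2 .
\]
The walls should force $a_j-a_{j+1}\approx2\pi\hbar(n_j+1)/(NL)$ with integers $n_j\ge0$, and their scattering phase corrects this by powers of $1/L$. The difficulty lies in the exponentially small corrections. These are expected to involve the powers of both $m=\Lambda^{2N}=e^{-NL}$ and $m^{2\pi/\hbar}$.

We therefore introduce \emph{dual} variables. If $y$ is one of $x,p,u,a,L$, we put $\tilde y=2\pi y/\hbar$. We also put $\tilde\hbar=4\pi^2/\hbar$, $\tilde\Lambda=e^{-\tilde L/2}$ and $\tilde m=e^{-N\tilde L}$. The operators $\tilde H_k$ are given by \eqref{eq:H} in the dual variables, and their eigenvalues define $\tilde t(\tilde u)$.

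\subsection{The Hatsuda--Mari\~no conjecture}
The conjecture involves two formal power series in $m$. For a function of $u$ with an imaginary period, $\langle\,\cdot\,\rangle$ denotes its mean along a vertical line.

The first series is the inverse of the \emph{quantum mirror map}. It is the unique series $T(u;a,m,\hbar)=t_a(u)+O(m)$ of the form \eqref{eq:t} for which the solution $Y=t_a+O(m)$ of
\begin{equation}\label{eq:Y}
 Y(u)+\frac m{Y(u+\ii\hbar)}=T(u)
\end{equation}
satisfies $\langle\log(Y/t_a)\rangle=0$ in each strip $a_{j+1}<\Re u<a_j$. At each order these conditions prescribe the residues of $T/t_a$ at the points $a_j$, which gives the uniqueness.

The second comes from Nekrasov's five-dimensional partition function \cite{Nek}. With $z_i=e^{u_i}$, $q_1=e^{\epsilon_1}$, $q_2=e^{\epsilon_2}$ and $|q_1|,|q_2|<1$, it is
\begin{multline}\label{eq:Z}
 Z=\sum_{d\ge0}\frac{m^d}{d!\,(1-q_2)^d}\Bigl\langle\prod_{i=1}^d\frac1{t_a(u_i)\,t_a(u_i+\epsilon_1+\epsilon_2)}\\
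 \times\prod_{i\ne j}\frac{z_i-z_j}{z_i-q_2z_j}\prod_{i,j}\frac{z_i-q_1q_2z_j}{z_i-q_1z_j}\Bigr\rangle ,
\end{multline}
where all $u_i$ run over one vertical line with $a_1<\Re u<a_N-\Re\epsilon_1$. Taking residues gives the usual sum over $N$-tuples of partitions \cite{FML}, and $(-1)^Nm$ is the instanton parameter of \cite{NY}. The coefficients are thus rational in $q_1^{1/2}$, $q_2^{1/2}$ and $e^{a_j/2}$, so we may set $\epsilon_1=\ii\hbar$. Put
\[
 W(a,m,\hbar)=\ii\lim_{\epsilon_2\to0}\epsilon_2\log Z
 =-\ii m\sum_j\frac1{t_a'(a_j)\,t_a(a_j+\ii\hbar)}+O(m^2).
\]
With $a_{jl}=a_j-a_l$, the polynomial part of the free energy and the Nekrasov--Shatashvili series are
\begin{align*}
 F_0&=\frac{NL}{2\hbar}|a|^2+\sum_{j<l}\Bigl(\frac{a_{jl}^3}{6\hbar}-\Bigl(\frac\hbar{12}+\frac{\pi^2}{3\hbar}\Bigr)a_{jl}\Bigr),\\
 F(a,m,\hbar)&=W(a,m,\hbar)-\sum_{j<l}\sum_{k\ge1}\frac{\cot(k\hbar/2)}{k^2}\,e^{-ka_{jl}} .
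\end{align*}
Write $\partial_j=\partial/\partial a_j$ and $D_j=\partial_j-\partial_{j+1}$. In our variables the conjecture of \cite{HM} reads as follows.

\begin{conjecture}[Hatsuda--Mari\~no]\label{conj}
The joint eigenvalues of $H_1,\dots,H_{N-1}$ are labelled by $n\in\Z_{\ge0}^{N-1}$. The eigenvalue with label $n$ is $t=T(\,\cdot\,;a,m,\hbar)$, where
\begin{equation}\label{eq:HM}
 D_jF_0+(D_jF)(a,m,\hbar)+(D_jF)(\tilde a,\tilde m,\tilde\hbar)=2\pi\bigl(n_j+\tfrac12\bigr),\qquad 1\le j<N .
\end{equation}
\end{conjecture}

The cotangent series can be summed. Consider the odd function
\begin{equation}\label{eq:theta}
 \vartheta(x)=\int_0^\infty\Bigl(\frac{2x}{\pi\hbar s}-\Bigl(\coth\pi s\,\coth\frac{\hbar s}2-1\Bigr)\sin xs\Bigr)\frac{ds}s .
\end{equation}
Shifting the contour shows that $\vartheta'(x)=|x|/\hbar+O(1)$ on $\R$, and that
\[
 \vartheta(x)=\frac\pi2+\frac{x^2}{2\hbar}-\frac\hbar{12}-\frac{\pi^2}{3\hbar}
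 +\sum_{k\ge1}\frac{\cot(k\hbar/2)}ke^{-kx}+\sum_{k\ge1}\frac{\cot(k\tilde\hbar/2)}ke^{-k\tilde x}
\]
for those $x>0$ at which both series converge. We therefore understand \eqref{eq:HM} as
\begin{equation}\label{eq:QC}
\begin{gathered}
 \Phi_j-\Phi_{j+1}=2\pi(n_j+1),\qquad 1\le j<N,\\
 \Phi_j=\frac{NLa_j}\hbar+\sum_l\vartheta(a_{jl})+(\partial_jW)(a,m,\hbar)+(\partial_jW)(\tilde a,\tilde m,\tilde\hbar).
\end{gathered}
\end{equation}

\subsection{Toda lattices and Baxter equations}
The non-relativistic periodic Toda lattice is well understood. Its quantization conditions go back to Gutzwiller \cite{Gut} and to Pasquier and Gaudin \cite{PG}, and completeness was addressed by An \cite{An}. Nekrasov and Shatashvili \cite{NS} proposed to express these conditions through instanton counting, and Kozlowski and Teschner \cite{KT} connected the two descriptions.

For the relativistic lattice, Kharchev, Lebedev and Semenov-Tian-Shansky \cite{KLS} found the dual Hamiltonians and the pair of Baxter equations \eqref{eq:Bax}. They built eigenfunctions from entire solutions of this pair. Kashaev and Sergeev \cite{KS} studied the pair for $N=2$, and Babelon, Kozlowski and Pasquier \cite{BKP1,BKP2} did so for general $N$. Their conditions of Bethe type are derived for non-real $\hbar$, where theta functions are available. For real $\hbar$ the period lattice degenerates, and the poles of the natural solutions become dense on lines.

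For $N=2$ the operator $H_1$ is the quantized mirror curve of local $\mathbb P^1\times\mathbb P^1$. In that case \eqref{eq:HM} was proposed by Wang, Zhang and Huang \cite{WZH}, following Grassi, Hatsuda and Mari\~no \cite{GHM}. The many-body conjecture was tested numerically in \cite{HM}, and matching eigenfunctions were proposed in \cite{Sci}. Related one-particle predictions, for deformed Schr\"odinger operators, were derived recently in \cite{BGR}. For real $\hbar$ and $N\ge3$ we know of no earlier proof that any eigenvalue satisfies \eqref{eq:HM}, or that the labels are complete.

\subsection{Main results}
The first theorem holds for every $\hbar$.

\begin{theorem}\label{thm:facts}
Let $N\ge2$ and $\hbar>0$.
\begin{enumerate}
\item The self-adjoint operators $H_k,\tilde H_k$ have a joint orthonormal eigenbasis. Its vectors and eigenvalues can be chosen real-analytic in $L\in\R$.
\item For every joint eigenvalue $(t,\tilde t)$ there is an entire function $Q\not\equiv0$ with
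\begin{equation}\label{eq:Bax}
\begin{aligned}
 t(u)Q(u)&=\Lambda^N\bigl(\ii^NQ(u+\ii\hbar)+\ii^{-N}Q(u-\ii\hbar)\bigr),\\
 \tilde t(\tilde u)Q(u)&=\tilde\Lambda^N\bigl(\ii^NQ(u+2\pi\ii)+\ii^{-N}Q(u-2\pi\ii)\bigr).
\end{aligned}
\end{equation}
\end{enumerate}
\end{theorem}

For the conjecture we need one hypothesis. Put $q=e^{\ii\hbar}$.
\begin{enumerate}
\item[(H)] There is $C_0\ge1$ such that $|1-q^k|\ge C_0^{-k}$ for all $k\ge1$.
\end{enumerate}
It holds for almost every $\hbar$, and it holds for $\hbar$ exactly when it holds for $\tilde\hbar$. If it fails, the cotangent series in $F$ has undefined or unbounded terms at every $a$. Put
\[
 R=NL+a_1-a_N,\qquad
 \cA_L=\{a\in\fa:\ R\ge R_0,\ \ a_j-a_{j+1}\ge R^{-2}\ \text{for } 1\le j<N\}.
\]

\begin{maintheorem}
Assume \textup{(H)}. The eigenbasis of Theorem~\ref{thm:facts} can be labelled bijectively by $n\in\Z_{\ge0}^{N-1}$, independently of $L$, so that the following holds. For every $L_*\in\R$ there are constants $R_0$ and $C_*$ such that, for $L\ge L_*$:
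\begin{enumerate}
\item the series $T$ and $D_jW$, and their duals, converge on $\cA_L$;
\item if $L+\sum n_j\ge C_*$, then \eqref{eq:QC} has exactly one solution $a\in\cA_L$, and
\[
 t_n=T(\,\cdot\,;a,m,\hbar),\qquad \tilde t_n=T(\,\cdot\,;\tilde a,\tilde m,\tilde\hbar).
\]
\end{enumerate}
\end{maintheorem}

Thus at weak coupling the convergent series give the whole spectrum, with multiplicities. At any coupling they give all but finitely many eigenvalues. The others are the analytic continuations in $L$ of the same solutions, since each $t_n$ is analytic on $\R$. When (H) fails, in particular for rational $\hbar/2\pi$, we prove only that the spectrum is the limit of the spectra just described (Remark~\ref{rem:all}).

\emph{Method.} We follow the scheme that Shapiro \cite{Sh} uses for Dirichlet determinants of discrete Schr\"odinger operators with complex potential. He normalizes solutions at the two ends and expresses their connection by a Wronskian, which is periodic in the continuous variable. Its Fourier modes are then found on lines that avoid the turning points. Along a progression $u+\ii\hbar\Z$, the first equation in \eqref{eq:Bax} is, up to a gauge, a discrete Schr\"odinger equation with complex potential $t$ and constant hopping $\Lambda^N$. Its turning points cluster near the lines $\Re u=a_j$, and we compute the periodic Wronskians between these lines. Here the second equation acts on the Wronskians and fixes all their Fourier modes up to one constant. The answer is therefore exact rather than asymptotic.

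Periodic Wronskians are basic to the work of Buslaev and Fedotov \cite{BF}. Cancelling the poles of two Baxter solutions is the idea of \cite{PG}, and products of a solution with its dual appear in \cite{KS,BKP2}. Other borrowed ideas are credited where they occur.

\subsection{Organization of the paper}
Section~\ref{sec:facts} proves Theorem~\ref{thm:facts}, and Section~\ref{sec:weak} attaches quantum numbers to the eigenvectors. Section~\ref{sec:two} constructs the solutions normalized at the two ends, and Section~\ref{sec:NS} relates them to $W$. Section~\ref{sec:proof} proves the Main Theorem, and Section~\ref{sec:open} lists open questions.

\section{Proof of Theorem~\ref{thm:facts}}\label{sec:facts}

We construct a compact operator that commutes with all the Hamiltonians, as in Ruijsenaars' Hilbert--Schmidt approach to elliptic systems \cite{R09}. Its kernel is a relativistic version of that of \cite{PG}. In other gauges it appears in \cite{HR,BKP1}.

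\subsection{Quadratic forms}\label{sec:forms}
Let $\cD$ be the space of entire functions on $\fa\otimes\C$ that satisfy a bound $|\psi(x+\ii y)|\le Ce^{-c|x|^2+C|y|^2}$ with $c>0$. It is invariant under every $e^\ell$, and $J_\varepsilon=e^{-\varepsilon|p|^2}e^{-\varepsilon|x|^2}$ maps $L^2$ into $\cD$. Moving $e^\ell$ through $J_\varepsilon$ only shifts the arguments of the Gaussians by imaginary constants. Hence $e^\ell J_\varepsilon\psi\to e^\ell\psi$ on the domain of $e^\ell$, and $\cD$ is a core for all our forms.

The product $e^\ell e^{\ell'}$ equals $e^{\ell+\ell'}$ up to a phase. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:convex}
 M_\psi(\ell)=\|e^{\ell/2}\psi\|^2\quad\text{is a log-convex function of }\ell ,
\end{equation}
first for $\psi\in\cD$ and then, using $J_\varepsilon$, for all $\psi$. The linear parts of the exponents in $H_1$ are $p_j$ and $p_j+x_j-x_{j+1}$. They span the space of linear forms and add up to zero, so their convex hull is a neighbourhood of $0$. Thus the form of $H_1$ controls $\|e^{c|x|}\psi\|$ and $\|e^{c|p|}\psi\|$ for some $c>0$. In particular, $H_1$ has compact resolvent and its form domain lies in $L^1$.

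\subsection{The Baxter operator}\label{sec:gamma}
Put $\delta=(\hbar+2\pi)/4$. We use the hyperbolic gamma function
\[
 G(z)=\exp\Bigl(\ii\int_0^\infty\Bigl(\frac{\sin zs}{2\sinh\pi s\,\sinh(\hbar s/2)}-\frac z{\pi\hbar s}\Bigr)\frac{ds}s\Bigr),\qquad|\Im z|<2\delta ,
\]
and the following of its properties \cite{R97,Ra}. It extends meromorphically and is invariant under duality. It satisfies $\overline{G(\bar z)}=G(-z)=1/G(z)$ and
\[
 G(z+\ii\hbar/2)=2\cosh(z/2)\,G(z-\ii\hbar/2).
\]
Its poles are $-2\ii\delta-\ii\hbar\Z_{\ge0}-2\pi\ii\Z_{\ge0}$, and the first one is simple. As $z\to\infty$ in a small sector around $\pm\R_+$, the function $G(z)e^{\pm\ii z^2/4\hbar}$ tends to a non-zero constant. This convergence is locally uniform for complex $\hbar$ near $\R_+$.

The function $\chi(z)=e^{-\ii z^2/4\hbar}G(z)$ therefore satisfies
\begin{equation}\label{eq:chi}
 \chi(z+\ii\hbar/2)=(1+e^z)\chi(z-\ii\hbar/2),\qquad
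 |\chi(r-\ii\eta)|\le C\min\{1,e^{-\eta r/\hbar}\}
\end{equation}
for real $r$ and $0<\eta<2\delta$. We call $\eta$ the \emph{depth} of such a factor. Put
\begin{gather*}
 f_j=\chi(x_j-y_j-\tfrac L2-\ii\delta),\qquad g_j=\chi(y_j-x_{j+1}-\tfrac L2-\ii\delta),\\
 K_u(x,y)=\prod_je^{\ii u(x_j-y_j)/\hbar}f_jg_j,\qquad
 (\cQ_u\phi)(x)=\int_\R\int_\fa K_u(x+\sigma\mathbf 1,y)\phi(y)\,dy\,d\sigma .
\end{gather*}
The kernel is invariant under duality, so each statement about $H_k$ below also holds for $\tilde H_k$. Let $H_k'$ be defined like $H_k$, with the product in \eqref{eq:H} replaced by $\prod_{j\in I,\,j-1\notin I}(1+e^{x_{j-1}-x_j-L})$.

\begin{lemma}\label{lem:HS}
For real $u$ the operators $\cQ_u$ are Hilbert--Schmidt, with bounded norms, and depend continuously on $u$. Moreover, $\cQ_u$ maps $L^2$ boundedly into the form domain of $H_k$, and $\cQ_u^*$ maps it boundedly into that of $H_k'$.
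\end{lemma}

\begin{proof}
The $2N$ numbers $x_j-y_j$ and $y_j-x_{j+1}$ add up to zero, and they determine $(x,y)$ up to a common translation. So if all depths lie in $(0,2\delta)$, then \eqref{eq:chi} gives exponential decay on $\fa\times\fa\times\R$. This proves the first claim.

Next shift the $\sigma$-contour so that each $f_j$ has a small depth $\eta$ and each $g_j$ has depth $2\delta-\eta$. For $j\in I$, the operator $e^{p_I/2}$ changes the depths of $f_j$ and $g_{j-1}$ to $\eta+\hbar/2$ and $\pi-\eta$. Both lie in $(0,2\delta)$. If $j\in I$ and $j+1\notin I$, then $f_j$ and $g_j$ both have depth greater than $\hbar/2$. Their product absorbs the weight $e^{(x_j-x_{j+1})/2}$ and still decays. For the adjoint we shift $y_j$ by $\ii\hbar/2$ for $j\in I$, and use the pair $g_{j-1},f_j$ in the same way.
\end{proof}

\begin{lemma}\label{lem:TQ}
For $\phi,\psi\in\cD$ the function $Q_{\phi,\psi}(u)=e^{-\ii Nu^2/4\hbar}(\cQ_u\phi,\psi)$ is entire. In horizontal strips it is $O(e^{\varepsilon|u|^2})$ for every $\varepsilon>0$. With $H_0=H_N=1$,
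\begin{gather}
 Q_{\phi,H_k\psi}=Q_{H_k'\phi,\psi},\label{eq:inter}\\
 \sum_{k=0}^N(-1)^ke^{(N/2-k)u}Q_{\phi,H_k\psi}(u)=\Lambda^N\bigl(\ii^NQ_{\phi,\psi}(u+\ii\hbar)+\ii^{-N}Q_{\phi,\psi}(u-\ii\hbar)\bigr).\label{eq:TQ}
\end{gather}
\end{lemma}

\begin{proof}
Rotate $x$, $y$ and $\sigma$ by $e^{-\ii\varepsilon}$. For small $\varepsilon$ no pole is crossed, and the kernel acquires Gaussian decay at a rate proportional to $\varepsilon$. This gives the first two claims. It also shows that all terms are analytic in $\hbar$. We may thus assume that $\hbar$ is small, and move the difference operators onto the kernel without crossing poles.

Put $\alpha_j=e^{x_j-y_j-L/2-\ii\delta-\ii\hbar/2}$ and $\beta_j=e^{y_j-x_{j+1}-L/2-\ii\delta+\ii\hbar/2}$. The shifts $x_j\mapsto x_j-\ii\hbar$ and $y_j\mapsto y_j+\ii\hbar$ multiply $K_u$ by $e^u\rho_j$ and $e^u\rho_j'$, respectively, where
\[
 \rho_j=\frac{1+\beta_{j-1}}{1+\alpha_j},\qquad\rho_j'=\frac{1+\beta_j}{1+\alpha_j}.
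\]
The factors in $H_k$ become $1-\alpha_j\beta_j$, and those in the transpose of $H_k'$ become $1-\beta_{j-1}\alpha_j$. Hence $\sum_k\zeta^ke^{-ku}H_k$, acting on $x$, multiplies $K_u$ by $\tr X_1\cdots X_N$. The transposed primed sum, acting on $y$, multiplies it by $\tr X_1'\cdots X_N'$. Here
\[
 X_j=\begin{pmatrix}1+\zeta\rho_j&-\zeta\rho_j\alpha_j\\ \beta_{j-1}&0\end{pmatrix},\qquad
 X_j'=\begin{pmatrix}1+\zeta\rho_j'&\beta_j\\-\zeta\rho_j'\alpha_j&0\end{pmatrix}.
\]
The term $k=N$ is a shift of $\sigma$, which does not change the integral. Direct multiplication gives
\[
 X_j\Gamma_j=\Gamma_{j-1}X_j',\qquad
 \Gamma_j=\begin{pmatrix}1+\zeta(1+\beta_j)&\beta_j\\ \beta_j&-\beta_j\end{pmatrix}.
\]
So the two traces agree, which proves \eqref{eq:inter}.

For $\zeta=-1$ the vector $(1,-1)^{\sf T}$ is an eigenvector of every $X_j$, with eigenvalue $-\beta_{j-1}$. The trace is then $\prod(-\beta_j)+\prod\alpha_j\rho_j$. In the second term we use $K_u\prod\rho_j=e^{-Nu}K_u(x-\ii\hbar\mathbf 1,y)$ and shift $\sigma$ back. Under the integral, $e^{Nu/2}K_u$ times the trace thus becomes
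\[
 \Lambda^Ne^{\ii N\hbar/4}\bigl(\ii^Ne^{Nu/2}K_{u+\ii\hbar}+\ii^{-N}e^{-Nu/2}K_{u-\ii\hbar}\bigr).
\]
Multiplying by $e^{-\ii Nu^2/4\hbar}$ gives \eqref{eq:TQ}.
\end{proof}

\subsection{The joint eigenbasis}
Let $h_k,h_k'$ be the forms of $H_k,H_k'$. By Lemma~\ref{lem:HS} and \eqref{eq:inter}, we have $h_k(\cQ_u\phi,\psi)=h_k'(\phi,\cQ_u^*\psi)$ on the form domains. Hence $\cQ_u$ intertwines the resolvents of $H_k'$ and $H_k$. It follows that the compact positive operator
\[
 A=\int_\R e^{-u^2}\cQ_u\cQ_u^*\,du
\]
commutes with the resolvents of all $H_k$ and $\tilde H_k$.

We claim that $A$ is injective. Its kernel is invariant under the resolvent of $H_1$, so it suffices to consider $\psi\in\ker A\cap L^1$. Then $\cQ_u^*\psi=0$ for all real $u$, and Fourier inversion gives
\[
 \int_\fa\overline{\psi(x)}\,K_0(x+\sigma\mathbf 1,y)\,dx=0\qquad(\sigma\in\R,\ y\in\fa).
\]
Multiply by $e^{\ii N(\sigma-L/2-\ii\delta)^2/2\hbar}$ and let $\sigma\to+\infty$. By \eqref{eq:chi} the kernel stays bounded, and it tends to a non-zero multiple of $e^{-\ii|x-y|^2/2\hbar}$. So the Fourier transform of $\bar\psi e^{-\ii|x|^2/2\hbar}$ vanishes, and $\psi=0$.

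Thus $L^2$ is the sum of the finite-dimensional eigenspaces of $A$, and these reduce all the Hamiltonians. On $\cD$ the Hamiltonians commute; for $H_k$ and $\tilde H_l$ this holds term by term. Pairing with $\cD$ shows that they commute on each eigenspace of $A$. This gives a joint eigenbasis.

The forms are holomorphic in $L$ and have fixed domains, and $H_1$ has compact resolvent. So $H_1$ has a complete system of finite-rank eigenprojections that are analytic in $L\in\R$ \cite[Ch.~VII, \S\S3--4]{Ka}. On their ranges the other resolvents are commuting analytic Hermitian matrices. We diagonalize them one after another by Rellich's theorem. This proves part~(1).

\subsection{An entire solution}
Let $\Psi$ be a joint eigenvector. Since $A$ is injective, there is $\phi\in\cD$ such that $Q=Q_{\phi,\Psi}$ is a non-zero bounded continuous function on $\R$. For $w\notin\R$ put
\[
 \mathcal Cg(w)=\frac1{2\pi\ii}\int_\R\frac{g(u)\,e^{-(u-w)^2}}{u-w}\,du .
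\]
Apply $\mathcal C$ to \eqref{eq:TQ} with $|\Im w|>\hbar$ and shift contours. Then use \eqref{eq:inter} and let $\psi\to\Psi$ in $L^2$. We get
\[
 \mathcal C(tQ)(w)=\Lambda^N\bigl(\ii^N\mathcal CQ(w+\ii\hbar)+\ii^{-N}\mathcal CQ(w-\ii\hbar)\bigr).
\]
The difference $\mathcal C(tQ)-t\,\mathcal CQ$ is entire. So the restrictions of $\mathcal CQ$ to the two half-planes solve the same inhomogeneous difference equation with entire data, and this equation continues both to entire functions. Their difference equals $Q$ on $\R$ and solves the first equation in \eqref{eq:Bax}. The second follows by duality. \qed

\section{Weak coupling and the quantum numbers}\label{sec:weak}

We call the analytic families of Theorem~\ref{thm:facts}(1) \emph{branches}. For $n\in\Z_{\ge0}^{N-1}$ define $\kappa(n)\in\fa$ by $\kappa_j-\kappa_{j+1}=2\pi(n_j+1)/N$.

\begin{proposition}\label{prop:labels}
Let $\hbar\ne2\pi$. The branches can be labelled bijectively by $n\in\Z_{\ge0}^{N-1}$ so that, as $L\to+\infty$, both $(L/\hbar)^Nt_n(\hbar U/L)$ and $(\tilde L/\tilde\hbar)^N\tilde t_n(\tilde\hbar U/\tilde L)$ tend to $\prod_j(U-\kappa_j(n))$, locally uniformly in $U\in\C$.
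\end{proposition}

By duality we may assume that $\theta=2\pi/\hbar>1$. Write
\[
 H_1=N+B(p)+\sum_je^{\ell_j},\qquad B(p)=\sum_j(e^{p_j}-1-p_j),
\]
where $\ell_j=p_j+x_j-x_{j+1}-L$. On $\fa$ we have $B\ge c|p|^2$ and $B\ge c(e^{p_j/2}-1)^2$. The next lemma shows that every branch descends to the bottom of the spectrum. This is what makes the labelling complete.

\begin{lemma}\label{lem:virial}
Along each branch, the eigenvalue $N+\lambda$ of $H_1$ satisfies $\lambda=O(L^{-2})$ as $L\to+\infty$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the eigenvector. Put $M=M_\Psi$ and $V=\sum M(\ell_j)$, and write $[g]=(g(p)\Psi,\Psi)$. Then $[B]=\lambda-V$, and first-order perturbation theory gives $\lambda'=-V$. The eigenvalue of $\tilde H_1$ also decreases with $L$. By \eqref{eq:convex}, for $L\ge2$ we therefore have $M\le C$ on the convex hull of the $\theta p_j$ and $\theta\ell_j$.

Since $\theta>1$, the function $M$ is finite near each exponent $\ell$ of $H_1$. So $e^{\ell/2}\Psi$ has exponential moments in $x$ and $p$. Consequently $\Psi$ is differentiable in the form norm under the unitary dilations $(x,p)\mapsto(e^\tau x,e^{-\tau}p)$. The form is stationary at an eigenvector, and this gives the virial identity
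\[
 [B_1]=LV+\sum_j\frac d{d\tau}\Big|_{\tau=0}M\bigl(\ell_j+\tau(\ell_j-2p_j)\bigr),\qquad B_1=\sum_jp_j(e^{p_j}-1).
\]
As $-p_j=\sum_{l\ne j}p_l$, the argument of $M$ lies in the above convex hull for a fixed small $\tau>0$. By log-convexity the $j$-th derivative is at most $CM(\ell_j)\log(C/M(\ell_j))$. Hence
\begin{equation}\label{eq:virial}
 [B_1]\le(L+C\log L)V+CL^{-10}.
\end{equation}
Since $B_1\ge B$, we get $\lambda\le-2L\lambda'+CL^{-10}$ for large $L$, and so $\lambda=O(L^{-1/2})$.

To improve this, put $g=1-e^{-|p|^2}$. Then $g\le CB$ and $B_1\ge(2-C\sqrt g)B$. Pair the eigenvalue equation with $g(p)\Psi$. Moving $e^{\ell_j/2}$ through $g(p)$ shifts $p$ by an imaginary constant and leaves $g$ bounded. Thus $[gB]\le C(\lambda^2+V)$, and
\[
 [\sqrt gB]\le C\lambda^{1/2}(\lambda^2+V)^{1/2}\le CL^{-1/4}\lambda+CL^{1/2}V .
\]
Now \eqref{eq:virial} gives $\lambda'\le-(2L^{-1}-CL^{-5/4})\lambda+CL^{-11}$. By Gronwall's inequality, $L^2\lambda$ is bounded.
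\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:labels}]
Rescale unitarily to $X=x/L$, and let $\Omega\subset\fa$ be the simplex $\{X_j-X_{j+1}<1,\ j\in\Z/N\Z\}$. By reflection in its walls, the Dirichlet Laplacian on $\Omega$ has an orthonormal eigenbasis $e_n$, where $e_n$ is proportional to $\det(e^{\ii\kappa_j(n)(X_l+l)})_{j,l}$. We refer to the form of $(L/\hbar)^2(H_1-N)$ as the \emph{energy}.

\emph{Convergence of the forms.} Let $\psi_L$ be unit vectors of bounded energy, with $L\to\infty$. They are bounded in the Sobolev space $H^1$, and $\|e^{p_j/2}\psi_L-\psi_L\|=O(1/L)$. Also
\[
 \|e^{(x_j-x_{j+1}-L)/2}e^{p_j/2}\psi_L\|=O(1/L).
\]
So $\psi_L\to0$ outside $\Omega$, and a subsequence converges in $L^2$ to some $f\in H^1_0(\Omega)$. By Fatou's lemma, the lower limit of the energy is at least $\frac12\|\nabla f\|^2$.

Conversely, for $g\in C_c^\infty(\Omega)$ put $g_L=e^{-|p|^2}g$. Every term of $H_k$ or $\tilde H_k$ that involves $x$ is exponentially small on $g_L$, as one sees by moving its $x$-dependent factor through the Gaussian. So the energy of $g_L$ tends to $\frac12\|\nabla g\|^2$. By the min--max principle, the eigenvalues of the energy converge, with multiplicities, to the numbers $\frac12|\kappa(n)|^2$.

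\emph{Joint eigenvectors.} Suppose that the $\psi_L$ are joint eigenvectors. The terms of $\sum(-1)^ke^{(N/2-k)u}H_k$ that do not involve $x$ add up to $\prod2\sinh((u-p_j)/2)$. Put $u=\hbar U/L$ and test against $g_L$, first for a function $g$ with $(f,g)\ne0$. We find that $(L/\hbar)^Nt(\hbar U/L)$ tends to a polynomial $P(U)$, and that $\prod_j(U+\ii\,\partial/\partial X_j)f=P(U)f$ in $\Omega$. The coefficient of $U^{N-2}$ shows that $f$ is a Dirichlet eigenfunction, hence a finite combination of the $e_n$. These have distinct joint eigenvalues $\prod(U-\kappa_j(n))$, so $f$ is a multiple of a single $e_n$. The same argument applies to $\tilde t$.

\emph{Labels.} Fix a level $\mu$ different from all $\frac12|\kappa(n)|^2$. For large $L$ no branch has energy $\mu$, so the set of branches below $\mu$ no longer changes. It has as many elements as there are labels below $\mu$. Each of these branches is close, up to a phase, to one $e_n$. By continuity $n$ does not depend on $L$, and by orthogonality distinct branches have distinct labels. By Lemma~\ref{lem:virial}, every branch eventually lies below some $\mu$.
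\end{proof}

\section{Solutions normalized at the two ends}\label{sec:two}

From now on we assume (H). Put $\omega=\ii\hbar$ and $f^\pm(u)=f(u\pm\omega)$. Fix $a\in\fa$ with $a_1>\dots>a_N$. We look for corrections to the solutions of \eqref{eq:Bax} that are recessive as $\Im u\to+\infty$ and as $\Im u\to-\infty$. We take them in the form
\[
 v(u)=1+\sum_{j}\sum_{k\ge1}\frac{r_{jk}}{e^{u-a_j+k\omega}-1},\qquad
 v^*(u)=1+\sum_{j}\sum_{k\ge1}\frac{r^*_{jk}}{e^{u-a_j-k\omega}-1}.
\]
As in \cite{KT}, we start from $a$, impose the Wronskian relation, and recover $t$ afterwards. Put $t_{j,0}=t_a'(a_j)$, and $t_{j,i}=t_a(a_j+i\omega)$ for integers $i\ne0$. We require
\begin{equation}\label{eq:system}
\begin{gathered}
 r_{jk}=\frac{m^ks_j\,v^*(a_j-k\omega)}{\prod_{i=1}^kt_{j,-i}\,t_{j,1-i}},\qquad
 r^*_{jk}=\frac{m^ks_j^{-1}\,v(a_j+k\omega)}{\prod_{i=1}^kt_{j,i}\,t_{j,i-1}},\\
 s_j=\frac{v(a_j)}{v^*(a_j)} .
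\end{gathered}
\end{equation}
This system has a unique solution in formal power series in $m$, and $r_{jk},r^*_{jk}=O(m^k)$. The coefficients are rational in $e^{\omega/2}$ and $e^{a_j/2}$, so they make sense for generic complex $\omega$ as well. Put
\[
 \gamma=\min\{1,\ a_1-a_2,\dots,\ a_{N-1}-a_N\},\qquad \eta=|m|\,e^{-(a_1-a_N)}\gamma^{-2N}.
\]

\begin{lemma}\label{lem:conv}
There is $\eta_0=\eta_0(N,\hbar)>0$ such that the following holds for $\eta\le\eta_0$.
\begin{enumerate}
\item The solution of \eqref{eq:system} converges and is holomorphic on the complex $\gamma/10$-neighbourhood of $a$. There $|r_{jk}|+|r_{jk}^*|\le C\eta\gamma^2(2C_0)^{-k}$ and $\log s_j=O(\eta\gamma)$.
\item The functions $v,v^*$ are holomorphic off the lines $\Re u=a_j$, and they equal $1+O(\eta)$ at distance at least $\gamma/4$ from these lines. As $u\to a_j$ along the real axis, they tend to $v(a_j)$ and $v^*(a_j)$.
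\item For real $m$ we have $v^*(u)=\overline{v(\bar u)}$ and $|s_j|=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Euler's identity
\[
 \sum_{k\ge0}\frac{z^k}{(1-q)\cdots(1-q^k)}=\exp\sum_{k\ge1}\frac{z^k}{k(1-q^k)}
\]
and (H) give $\prod_{i\le k}|1-q^i|\ge C^{-k}$. Since $\sum_l|a_{jl}|\ge a_1-a_N$, on the stated neighbourhood we have
\[
 |t_{j,0}|\ge c\gamma^{N-1}e^{(a_1-a_N)/2},\qquad |t_{j,i}|\ge c|1-q^i|\,\gamma^{N-1}e^{(a_1-a_N)/2}.
\]
So $m^k$ divided by either denominator in \eqref{eq:system} has modulus at most $(C\eta\gamma^2)^k$.

We use the norm $\|r\|=\sup(2C_0)^k(|r_{jk}|+|r^*_{jk}|)$. By (H), for $k\ge0$,
\[
 |v(a_j+k\omega)-1|+|v^*(a_j-k\omega)-1|\le C\gamma^{-1}C_0^k\|r\| .
\]
Hence the right-hand side of \eqref{eq:system} maps a ball $\|r\|\le c\gamma$ holomorphically into the ball $\|r\|\le C\eta\gamma^2$. By Cauchy's estimate it is a contraction of the smaller ball when $\eta_0$ is small. This proves (1). Uniqueness of the fixed point gives (3). Part (2) follows from the bounds, by dominated convergence, because $|e^sq^k-1|\ge\frac13|q^k-1|$ for small real $s$.
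\end{proof}

\begin{lemma}\label{lem:wronskian}
With $T=T(\,\cdot\,;a,m,\hbar)$, the following identities hold as formal series:
\begin{gather}
 v\,v^{*+}-\frac{m\,v^+v^*}{t_at_a^+}=1,\label{eq:Wr}\\
 Tv=t_av^-+\frac{m\,v^+}{t_a^+},\qquad Tv^*=t_av^{*+}+\frac{m\,v^{*-}}{t_a^-}.\label{eq:Tv}
\end{gather}
For $\eta\le\eta_0$ the series $T$ converges, and the identities hold off the lines $\Re u=a_j$.
\end{lemma}

\begin{proof}
The coefficients of the left-hand side of \eqref{eq:Wr} are rational in $e^u$ and bounded as $\Re u\to\pm\infty$. They have at most simple poles, at $a_j+\omega\Z$. Put $r_{j0}=v(a_j)$ and $r^*_{j0}=v^*(a_j)$. For $k\ge1$, the residues at $a_j-k\omega$ and at $a_j+(k-1)\omega$ are
\begin{gather*}
 r_{jk}\,v^*(a_j-(k-1)\omega)-\frac{m\,r_{j,k-1}\,v^*(a_j-k\omega)}{t_{j,-k}\,t_{j,1-k}},\\
 r^*_{jk}\,v(a_j+(k-1)\omega)-\frac{m\,r^*_{j,k-1}\,v(a_j+k\omega)}{t_{j,k}\,t_{j,k-1}} .
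\end{gather*}
Both vanish by \eqref{eq:system}. Letting $\Re u\to+\infty$ gives \eqref{eq:Wr}.

Now define $T$ by the first identity in \eqref{eq:Tv}. The second follows from \eqref{eq:Wr} at $u$ and at $u-\omega$. By the first identity, the coefficients of $T$ can have poles only at $a_j-k\omega$ with $k\ge1$. By the second, they can have poles only at $a_j+k\omega$ with $k\ge1$. So they have none. Since $T/t_a$ is $2\pi\ii$-periodic and tends to $1$ as $\Re u\to\pm\infty$, the series $T$ has the form \eqref{eq:t}. Finally, $Y=t_av^-/v$ solves \eqref{eq:Y}, and $\log(Y/t_a)=\log v^--\log v$ has mean zero in every strip. So $T$ is the series of Section~\ref{sec:intro}. Its convergence follows from \eqref{eq:Tv} for large $\Re u$.
\end{proof}

\section{The instanton series}\label{sec:NS}

\begin{proposition}\label{prop:NS}
The limit defining $W$ exists, and $s_j/s_{j+1}=\exp(\ii D_jW)$ as formal series in $m$.
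\end{proposition}

The proof passes through the integral equation \eqref{eq:TBA}. It is due to Nekrasov and Shatashvili \cite{NS}, and Meneghelli and Yang \cite{MY} derived it from a Mayer expansion. We include a short derivation in our normalization. The last step parallels \cite{KT}.

\begin{proof}
All coefficients are rational. We may therefore take $\omega=\epsilon_1$ with large negative real part, and $\epsilon_2=-\varepsilon$ with $\varepsilon\downarrow0$. Means are taken over the contour in \eqref{eq:Z}. Cauchy's determinant formula reads
\[
 \det\Bigl(\frac1{1-q_2z_j/z_i}\Bigr)=\frac{q_2^{d(d-1)/2}}{(1-q_2)^d}\prod_{i\ne j}\frac{z_i-z_j}{z_i-q_2z_j}.
\]
Hence $Z$ is the value at $\tau=1$ of
\[
 Z_\tau[f]=\sum_d\frac1{d!}\Bigl\langle\det\Bigl(\frac{f(u_i)}{1-q_2z_j/z_i}\Bigr)\exp\Bigl(\frac{\tau\varepsilon}2\sum_{i,j}P_\varepsilon(z_i/z_j)\Bigr)\Bigr\rangle ,
\]
where
\[
 f(u)=\frac{me^{-\varepsilon/2}}{t_a(u)\,t_a(u+\omega-\varepsilon)},\qquad
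 P_\varepsilon(z)=1+\sum_{l\ne0}q_1^{|l|}\,\frac{1-e^{-\varepsilon|l|}}{\varepsilon|l|}\,z^l .
\]
On the unit circle $P_\varepsilon$ tends smoothly to $P(z)=\sum_lq_1^{|l|}z^l$.

Treat $f$ as an arbitrary smooth function, and write $\varepsilon\log Z_\tau[f]=\sum_d\mu_d(f^{\otimes d})$ with symmetric distributions $\mu_d$ on the $d$-torus. At $\tau=0$ we have $Z_0[f]=\det(1+f\Pi)$, where $\Pi$ multiplies $z^k$ by $q_2^k$ for $k\ge0$ and by $0$ otherwise. In the Fourier basis one sees that $\varepsilon\tr(f\Pi)^d\to\langle f^d\rangle/d$. So at $\tau=0$ the $\mu_d$ converge, and $\mu_d(f^{\otimes d})\to(-1)^{d-1}\langle f^d\rangle/d^2$. Differentiation in $\tau$ gives, up to symmetrization,
\[
 \partial_\tau\mu_d=\frac\varepsilon2\sum_{i,j}P_\varepsilon(z_i/z_j)\,\mu_d
 +\frac12\sum_{d'+d''=d}\ \sum_{i\le d'<j}P_\varepsilon(z_i/z_j)\,\mu_{d'}\otimes\mu_{d''}.
\]
By induction on $d$, the limit $\mathcal F_\tau[f]=\lim\varepsilon\log Z_\tau[f]$ exists. Define $\varrho$ by $\delta\mathcal F_\tau=\langle\varrho\,\delta\log f\rangle$. Then $\partial_\tau\mathcal F_\tau=\frac12\langle\varrho\,(P*\varrho)\rangle$, and $\varrho=\log(1+f)$ at $\tau=0$. The method of characteristics gives, at $\tau=1$,
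\begin{equation}\label{eq:TBA}
 \varrho=\log\bigl(1+fe^{P*\varrho}\bigr),\qquad f=\frac m{t_at_a^+}.
\end{equation}
This equation has a unique formal solution, and $W=-\ii\mathcal F_1$.

As functions of $z=e^u$, the coefficients of $\log v$ are holomorphic inside the contour, and those of $\log v^{*+}$ are holomorphic outside it, including at infinity. Hence
\[
 P*\log v=\log v^+,\qquad P*\log v^{*+}=\log v^* .
\]
So \eqref{eq:Wr} says precisely that $\varrho=\log v+\log v^{*+}$ solves \eqref{eq:TBA}. On the contour,
\[
 \partial_j\log f=\sum_{l\ge1}\bigl(e^{l(a_j-u)}-e^{l(u+\omega-a_j)}\bigr).
\]
Therefore $\langle\varrho\,\partial_j\log f\rangle=\log v(a_j)-\log v^*(a_j)-\log v(-\infty)$. The last term does not depend on $j$, and the proposition follows.
\end{proof}

\section{Proofs}\label{sec:proof}

\subsection{The periodic Wronskians}
We first prove the conjecture for a fixed label and very weak coupling.

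\begin{proposition}\label{prop:main}
Fix $n$. For large $L$ there is $a\in\fa$, with $La/\hbar\to\kappa(n)$, that solves \eqref{eq:QC} and satisfies $t_n=T(\,\cdot\,;a,m,\hbar)$ and $\tilde t_n=T(\,\cdot\,;\tilde a,\tilde m,\tilde\hbar)$.
\end{proposition}

\begin{proof}
\emph{Two sets of parameters.} By Proposition~\ref{prop:labels}, the real function $t=t_n$ has $N$ simple zeros $\hbar\kappa_j/L+o(1/L)$. They are real, and their sum is zero. On a complex $c/L$-neighbourhood of $\hbar\kappa/L$, Section~\ref{sec:two} shows that the zeros of $T(\,\cdot\,;a,m,\hbar)$ are $a_j+O(e^{-cL})$. They are holomorphic in $a$, and real for real $a$. A contraction argument gives a real $a$ with $t=T(\,\cdot\,;a,m,\hbar)$. In the same way $\tilde t=T(\,\cdot\,;\tilde b,\tilde m,\tilde\hbar)$ for a real $b$. Both $La/\hbar$ and $Lb/\hbar$ tend to $\kappa$, but we do not yet know that $a=b$.

Let $\tilde v,\tilde v^*,\tilde s_j$ be the objects of Section~\ref{sec:two} for $(\tilde b,\tilde m,\tilde\hbar)$. We regard all dual objects as functions of $u$, and write $\tilde t_a(u)=t_{\tilde a}(\tilde u)$. Thus $v$ has period $2\pi\ii$, and $\tilde v$ has period $\ii\hbar$.

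\emph{Two solutions.} Put $S(u)=G(-u-2\ii\delta)$. By Section~\ref{sec:gamma}, $S$ has a simple pole at $0$, and it has no zeros or poles off the imaginary axis. It satisfies $\overline{S(\bar u)}=S(-u)$ and
\[
 S(u-\ii\hbar)=2\ii\sinh(u/2)\,S(u),\qquad S(u-2\pi\ii)=2\ii\sinh(\tilde u/2)\,S(u).
\]
The integral for $G$ and \eqref{eq:theta} give
\begin{equation}\label{eq:phase}
 -\frac{S(x)}{S(-x)}=\frac{S(x-\ii\hbar)}{S(-x-\ii\hbar)}=e^{\ii\vartheta(x)}.
\end{equation}
Let
\[
 \varphi(u)=e^{\ii NLu/2\hbar}\prod_jS(u-a_j),\qquad\varphi^*(u)=\overline{\varphi(\bar u)} .
\]
Then $\Lambda^N\ii^{-N}\varphi(u-\ii\hbar)=t_a(u)\varphi(u)$ and $\tilde\Lambda^N\ii^{-N}\varphi(u-2\pi\ii)=\tilde t_a(u)\varphi(u)$. By \eqref{eq:Tv}, the functions $\varphi v$ and $\varphi^*v^*$ solve the first equation in \eqref{eq:Bax} in each strip
\[
 \Sigma_j=\{a_{j+1}<\Re u<a_j\},\qquad 1\le j<N .
\]
The Wronskian $Q_1Q_2^+-Q_1^+Q_2$ of two solutions is multiplied by $(-1)^N$ under $u\mapsto u+\ii\hbar$. For this pair it equals $\varphi\varphi^{*+}$, by \eqref{eq:Wr}, and it has no zeros in $\Sigma_j$.

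Let $Q$ be the entire solution of Theorem~\ref{thm:facts}(2). In $\Sigma_j$ we can write
\[
 Q=w\,\varphi v+w^*\varphi^*v^* ,
\]
where $w$ and $w^*$ are quotients of Wronskians. They are holomorphic and $\ii\hbar$-periodic, and they do not both vanish identically.

\emph{The dual equation acts on the Wronskians.} Insert this decomposition into the second equation in \eqref{eq:Bax} and divide by $\tilde t_a$. Since $v$ and $v^*$ have period $2\pi\ii$, we obtain a combination of $\varphi v$ and $\varphi^*v^*$ with $\ii\hbar$-periodic coefficients. Both coefficients must vanish. For $w$ this means that
\begin{equation}\label{eq:w}
 \tilde t(u)\,w(u)=\tilde t_a(u)\,w(u-2\pi\ii)+\frac{\tilde m\,w(u+2\pi\ii)}{\tilde t_a(u+2\pi\ii)} .
\end{equation}
The function $\overline{w^*(\bar u)}$ satisfies the same equation.

We study \eqref{eq:w} on the middle line $\Re u=\xi$ of $\Sigma_j$. This line also separates $b_{j+1}$ from $b_j$, at a distance of order $1/L$. Put $\tilde Y(u)=\tilde t_b(u)\tilde v(u-2\pi\ii)/\tilde v(u)$. By \eqref{eq:Tv} we have $\tilde t(u)=\tilde Y(u)+\tilde m/\tilde Y(u+2\pi\ii)$. So the function
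\[
 \Delta(u)=\tilde t_a(u)\,w(u-2\pi\ii)-\tilde Y(u)\,w(u)
\]
satisfies
\[
 \Delta(u)=\frac{\tilde m\,\Delta(u+2\pi\ii)}{\tilde Y(u+2\pi\ii)\,\tilde t_a(u+2\pi\ii)} .
\]
On our line $|\tilde Y|$ and $|\tilde t_a|$ are at least $cL^{-N}$, while $\tilde m$ is exponentially small. Moreover $|\Delta|$ is periodic, hence bounded. Therefore $\Delta=0$, and $g=w/\tilde v$ satisfies
\begin{equation}\label{eq:g}
 \tilde t_a(u)\,g(u-2\pi\ii)=\tilde t_b(u)\,g(u).
\end{equation}

Apply this to a non-zero periodic solution of \eqref{eq:w}. Taking the mean of the logarithm of the modulus in \eqref{eq:g} gives $\sum_l|\xi-a_l|=\sum_l|\xi-b_l|$. This says that $a_1+\dots+a_j=b_1+\dots+b_j$. Since $j$ is arbitrary, $a=b$. Now \eqref{eq:g} shows that $g$ has the second period $2\pi\ii$. As $\hbar/2\pi$ is irrational, only its zeroth Fourier mode survives. Hence
\begin{equation}\label{eq:exact}
 Q=c_j\,\varphi\,v\,\tilde v+c_j^*\,\varphi^*v^*\tilde v^*\qquad\text{in }\Sigma_j ,
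\end{equation}
with constants $(c_j,c_j^*)\ne(0,0)$.

\emph{The edges of the strip.} Let $u$ tend to $a_l$ along the real axis within $\Sigma_j$, for $l=j$ and for $l=j+1$. The function $Q$ stays bounded, and $\varphi,\varphi^*$ have simple poles. By Lemma~\ref{lem:conv}(2), the other factors in \eqref{eq:exact} have non-zero limits. So the two poles cancel. By \eqref{eq:phase}, this means that $c_j\ne0$ and
\[
 \frac{c_j^*}{c_j}=(-1)^{N-1}s_l\,\tilde s_l\,\exp\Bigl(\frac{\ii NLa_l}\hbar+\ii\sum_k\vartheta(a_{lk})\Bigr),\qquad l=j,\ j+1 .
\]
By Proposition~\ref{prop:NS}, it follows that $\Phi_j-\Phi_{j+1}\in2\pi\Z$. This difference equals $NL(a_j-a_{j+1})/\hbar+o(1)$, which tends to $2\pi(n_j+1)$. This proves \eqref{eq:QC}.
\end{proof}

\subsection{Proof of the Main Theorem}
We label the branches as in Proposition~\ref{prop:labels}. Fix $L_*$ and take $R_0$ large. Constants may depend on $N$, $\hbar$ and $L_*$.

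\emph{Convergence.} On $\cA_L$ we have $\eta\le e^{-R}R^{4N}$, and the dual quantity is at most $Ce^{-2\pi R/\hbar}R^{4N}$. Part~(1) thus follows from Lemmas~\ref{lem:conv} and~\ref{lem:wronskian} and Proposition~\ref{prop:NS}. These also show that the instanton terms in \eqref{eq:QC} are real and analytic in $(a,L)$. By Cauchy's estimate, they and their first derivatives in $a$ are $O(e^{-cR})$.

\emph{Uniqueness.} Regard $(\Phi_j)$ as a vector field on $\fa$. Its derivative has the quadratic form
\[
 \frac{NL}\hbar|y|^2+\sum_{j<l}\vartheta'(a_{jl})(y_j-y_l)^2+O(e^{-cR})|y|^2,\qquad y\in\fa .
\]
Some gap $a_k-a_{k+1}$ is at least $(a_1-a_N)/N$, and $\sum_{j\le k<l}(y_j-y_l)^2\ge c|y|^2$ on $\fa$. Since $\vartheta'(x)=|x|/\hbar+O(1)$ and $L\ge L_*$, the form is at least $cR|y|^2$. The set $\cA_L$ is convex, so \eqref{eq:QC} has at most one solution in it. By the implicit function theorem, a solution in the interior depends analytically on $L$.

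\emph{Solutions avoid the boundary.} For $a_N\le y\le a_1$ we have
\[
 a_1-a_N\le\sum_l|y-a_l|\le N(a_1-a_N).
\]
Thus $NL/\hbar+\sum_l\vartheta'(y-a_l)$ lies between $cR$ and $CR$. Integrating over $a_{j+1}\le y\le a_j$, we see that a solution of \eqref{eq:QC} in $\cA_L$ satisfies
\begin{equation}\label{eq:gaps}
 \frac{c\,(n_j+1)}R\le a_j-a_{j+1}\le\frac{C(n_j+1)}R .
\end{equation}
In particular, its gaps are strictly greater than $R^{-2}$. Summing over $j$ gives $L+\sum n_j\le CR^2$. So $R>R_0$ whenever $L+\sum n_j\ge C_*$, provided that $C_*$ is large.

\emph{Continuation.} Fix $n$, and consider the half-line $L\ge\max\{L_*,\,C_*-\sum n_j\}$. For large $L$, Proposition~\ref{prop:main} gives a solution in $\cA_L$. By \eqref{eq:gaps}, solutions stay bounded and do not reach the boundary of $\cA_L$. Hence this solution continues to an analytic function $a(L)$ on the whole half-line. The coefficients of $T(\,\cdot\,;a(L),e^{-NL},\hbar)$ and of $t_n$ are analytic there, and they agree for large $L$. They therefore agree on the whole half-line. The same holds for $\tilde t_n$. \qed

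\begin{remark}[The remaining values of $\hbar$]\label{rem:all}
After the scaling $x=\sqrt\hbar\,X$, the exponents $\ell$ depend continuously on $\hbar$. The forms are then continuous in $\hbar$ on the core $\cD$, and lower semicontinuous under weak convergence. So the $H_k$ are strongly resolvent continuous in $\hbar$. The bounds of Section~\ref{sec:forms} are locally uniform in $\hbar$, so $H_1$ is norm resolvent continuous. Hence the joint spectrum depends continuously on $\hbar>0$, with multiplicities. Since (H) holds on a dense set, the Main Theorem determines the spectrum for every $\hbar$.
\end{remark}

\section{Open questions}\label{sec:open}

At rational $\hbar/2\pi$ the poles of the two series in \eqref{eq:HM} cancel term by term \cite{HM}. We have not shown that the regrouped series converges there. Our constant $\eta_0$ degenerates at such $\hbar$, and a proof would have to estimate the product $v\tilde v$ directly.

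At strong coupling we reach finitely many low eigenvalues only by continuation in $L$. It would be good to know whether the series converge at these eigenvalues too.

Franco, Hatsuda and Mari\~no \cite{FHM} extended the conjecture to all cluster integrable systems. Their Baxter equations can have order greater than two. The two periodic Wronskians of Section~\ref{sec:proof} would then be replaced by a larger family, and a compact Baxter operator has yet to be supplied.

\section*{Statement on the use of AI}
This paper was written by Claude, an AI system. No machine computation or formal verification was used.

\end{document}
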